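\documentclass[a4paper,11pt]{amsart}
\usepackage[hmargin=26mm,vmargin=28mm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,booktabs,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}

\newcommand\kk{\Bbbk}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\BB{\mathbb B}
\newcommand\RR{\mathscr R}
\newcommand\HH{\mathscr H}
\newcommand\bi{\mathbf i}
\newcommand\pb{{}^p b}
\newcommand\ph{{}^p h}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
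\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Des{Des}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sym{Sym}

\title[Gradings on blocks with abelian defect groups]
{Gradings on blocks with abelian defect groups:\\
Frobenius towers, parity sheaves and a question of Rouquier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brou\'e's conjecture predicts that a block with abelian defect groups
inherits a grading from its Brauer correspondent. Rouquier asked whether
this grading can be chosen to be non-negative. We show that the answer is
no. For every prime $p>10^8$ there are $p$-blocks of symmetric groups,
with non-trivial abelian defect groups, whose only non-negative grading
is the trivial one.

The proof rests on a doubling theorem. If the $p$-canonical and
Kazhdan--Lusztig bases differ for $\GL_n$, then some indecomposable parity
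sheaf on the flag variety of $\GL_{2n}$ is not perverse. Hence,
non-perverse parity sheaves occur for primes that are exponentially large
in the rank. We carry their endomorphisms into blocks of symmetric groups
using a tower of Frobenius algebras.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A block of a finite group has no obvious grading, but many blocks turn out
to have one. If $D$ is an abelian $p$-group and $E$ is a $p'$-group of
automorphisms of $D$, then in characteristic $p$ the group algebra of
$D\rtimes E$ is isomorphic to the graded algebra of its radical
filtration. Brou\'e's conjecture says that every block with defect group
$D$ is derived equivalent to such an algebra, possibly twisted by a
cocycle. Rouquier~\cite{Ro:Aut} showed that gradings can be transferred
along derived equivalences and along stable equivalences of Morita type.
So, conjecturally, every block with abelian defect groups carries a
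distinguished grading.

The transfer does not control the signs of the degrees. In his ICM
address~\cite[\S3.2]{Ro:ICM}, Rouquier raised the question of whether the
transferred grading can be chosen to be non-negative. This is possible for
cyclic defect groups, by work of Bogdanic~\cite{Bo}.

The symmetric groups are the natural test case in higher rank. A block of
weight $w$ has abelian defect groups exactly when $w<p$, and Brou\'e's
conjecture holds for these blocks~\cite{CK,CR}. Brundan and
Kleshchev~\cite{BK:Iso} gave them an explicit grading, the \emph{KLR
grading}. By~\cite{BK:Dec}, this makes the basic algebra of the block
non-negatively graded whenever James's conjecture holds, and so in
particular when $w\le4$; see~\cite{Fa}. Williamson~\cite{Wi:Torsion}
disproved James's conjecture. His examples come from intersection forms in
degree zero, however, so they do not rule out a non-negative grading.

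Our main result answers Rouquier's question. We work over an algebraically
closed field $\kk$ of odd characteristic $p$.

\begin{MainTheorem}[Theorem~\ref{T:Main}]\label{M:Main}
Suppose that $p>10^8$ and $200(\log p)^4\le w<p$. Then there is a block
$\BB$ of weight $w$ of a symmetric group such that every non-negative
grading on $\BB$, or on any algebra Morita equivalent to $\BB$, is
concentrated in degree zero.
\end{MainTheorem}

The range for $w$ is never empty. There are also smaller examples, such as
$p=28657$ and $w=20022$.

The proof has three steps. The first concerns the Hecke category. Call $p$
a \emph{torsion prime} for the symmetric group $W_n$ if the $p$-canonical
basis of its Hecke algebra is not the Kazhdan--Lusztig basis. A stronger
failure occurs when an indecomposable Soergel bimodule has an endomorphism
of negative degree or, equivalently, when an indecomposable parity sheaf
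is not perverse. In type~$A$ this was first seen by Libedinsky and
Williamson~\cite{LW}, for $p=2$. McNamara~\cite{Mc} gave examples for every
prime, in ranks larger than $p$. Baine and Tubbenhauer~\cite{BT} showed
that, for fixed $p$, almost all indecomposable parity sheaves fail to be
perverse as the rank grows. To reach abelian defect groups we need the
opposite regime, where $p$ is much larger than the rank.

\begin{MainTheorem}[Theorem~\ref{T:Doubling}]\label{M:Doubling}
If $p$ is a torsion prime for $W_n$, then some indecomposable Soergel
bimodule for $W_{2n}$ has a non-zero endomorphism of negative degree.
\end{MainTheorem}

Torsion primes grow at least exponentially with
$n$~\cite[Appendix]{Wi:Torsion}, so the same is now true of the primes for
which perversity fails. To prove Theorem~\ref{M:Doubling} we interleave
two permutations of $n$ letters. If all parity sheaves were perverse, then
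a certain multiplicity for $W_{2n}$ would be minus the square of a
multiplicity for $W_n$.

The second step moves these endomorphisms into a block of small weight.

\begin{MainTheorem}[Theorem~\ref{T:Transfer}]\label{M:Transfer}
Suppose that $p\ge2n+2$, and that some indecomposable Soergel bimodule for
$W_n$ has a non-zero endomorphism of negative degree. Then, for every
$w\ge n(n-1)$, some indecomposable projective module in a block of weight
$w$ has a non-zero endomorphism of negative KLR degree.
\end{MainTheorem}

One step of the proof parallels an argument of Mathas and Stroppel~\cite[\S\S6.5--6.7]{MS}. They
view the trace on a cyclotomic algebra as a \emph{top functional}, that
is, as a form that sees only the top degree. They compare it with the
trace on a model that is obtained by feeding a rank one cyclotomic algebra
back into their construction as its Frobenius algebra. This is their
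\emph{RaFH-CRaFH trick}. We iterate the rank one step to build a tower of
Frobenius algebras that maps onto the endomorphism algebra of a projective
module. The two traces live in the same degree, which forces the map to be
injective. This is what guarantees that our endomorphism survives in the
block. The passage from KLR algebras to flag varieties is due to Kashiwara
and Saito~\cite{KS}, Maksimau~\cite{Mak} and Williamson~\cite{Wi:James}.

Theorem~\ref{M:Transfer} is only about the KLR grading. The last step
shows that there is essentially no other.

\begin{MainTheorem}[Theorem~\ref{T:Proportional}]\label{M:Proportional}
Let $\BB$ be a block of weight $w$, where $1\le w<p$. Up to an
automorphism of $\BB$, any grading on $\BB$ agrees with a fixed rational
multiple of the KLR grading on the endomorphism algebras of all
indecomposable projective modules.
\end{MainTheorem}

\section{Notation and conventions}\label{S:Notation}

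Throughout, $\kk$ is an algebraically closed field of characteristic
$p>2$, and $\log$ is the natural logarithm. Let $W_n$ be the symmetric
group on $\{1,\dots,n\}$, with simple transpositions $s_i=(i,i+1)$, Bruhat
order $\le$ and longest element $w_0$. The right descent set of $y\in W_n$
is $\Des(y)=\{s_i\mid y(i)>y(i+1)\}$.

Gradings are $\Z$-gradings. A grading on an algebra $A$ is
\emph{non-negative} if $A_j=0$ for $j<0$, and it is \emph{trivial} if
$A=A_0$. We use the following facts about a finite dimensional graded
algebra $A$; see~\cite{GG}. The identity is a sum of orthogonal
homogeneous idempotents that are primitive in the ungraded sense. For such
an idempotent $f$, the graded algebra $fAf$ depends only on the
isomorphism class of the ungraded module $Af$. Every algebra that is
Morita equivalent to $A$ has a grading with the same graded algebras
$fAf$. The first fact also holds for $\Z^2$-gradings, because a generic
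homomorphism $\Z^2\to\Z$ does not change the homogeneous components.

\section{Non-perverse Soergel bimodules}\label{S:Soergel}

This section proves Theorem~\ref{M:Doubling}. Once the standard properties
of the $p$-canonical basis are in place, the argument is a calculation
with one unitriangular matrix.

\subsection{The $p$-canonical basis}

Let $R=\kk[x_1,\dots,x_n]$, with $\deg x_i=2$, and let $C$ be the
coinvariant algebra of $W_n$. For $y\in W_n$, let $B_y$ be the
indecomposable self-dual Soergel bimodule~\cite{So:Bimodules}. Let $\HH$
be the Hecke algebra of $W_n$ over $\Z[v^{\pm1}]$, with standard basis
$\{H_x\}$ and Kazhdan--Lusztig basis $b_y=\sum_xh_{x,y}H_x$, normalised so
that $b_s=H_s+v$. The characters of the bimodules $B_y$ form the
\emph{$p$-canonical basis}
\[
   \pb_y=\sum_x\ph_{x,y}H_x=\sum_xa_{x,y}b_x .
\]
Thus, $p$ is a torsion prime for $W_n$ if and only if $a=(a_{x,y})$ is not
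the identity matrix. We need the following known results.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The $a_{x,y}$ are bar-invariant elements of
  $\N[v^{\pm1}]$, with $a_{y,y}=1$ and $a_{x,y}=a_{x^{-1},y^{-1}}$. If
  $a_{x,y}\ne0$, then $x\le y$ and $\Des(x)\supseteq\Des(y)$
  \cite[Proposition~4.2]{JW}.
\item\label{S2} For a simple transposition $s$, the coefficients of
  $\pb_yb_s$ in the $p$-canonical basis are bar-invariant elements of
  $\N[v^{\pm1}]$ \cite[Proposition~4.2]{JW}.
\item\label{S3} The graded left $R$-module $\End^\bullet(B_y)$ is free of
  graded rank $\sum_x(\ph_{x,y})^2$ \cite[Theorem~5.15]{So:Bimodules}.
\item\label{S4} The category of Borel-equivariant parity complexes on the
  flag variety of $\GL_n(\mathbb C)$, with coefficients in $\kk$, is
  $R$-linearly equivalent to the category of Soergel bimodules. The
  indecomposable parity sheaf $\mathcal E_y$ corresponds to $B_y$, and
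  the polynomials $\ph_{x,y}$ record its stalks; see \cite{FW} and
  \cite[Part~III]{RW}.
\item\label{S5} Suppose that $p>n$, and set $\overline M=\kk\otimes_RM$.
  Then $\kk\otimes_R\Hom^\bullet(M,M')\cong
  \Hom^\bullet_C(\overline M,\overline{M'})$ for all Soergel bimodules $M$
  and $M'$. The $C$-modules $\overline{B_y}$ are indecomposable, and
  $\overline{B_{w_0}}$ is a shift of $C$; see \cite{So:Modules} and
  \cite[\S3]{Wi:Torsion}.
\end{enumerate}

\begin{Definition}
The bimodule $B_y$ is \emph{perverse} if $a_{x,y}\in\Z$ for all $x$.
\end{Definition}

The $h_{x,y}$ belong to $\N[v]$ and $h_{x,x}=1$. So, by \ref{S1}
and~\ref{S3}, the bimodule $B_y$ is not perverse if and only if it has a
non-zero endomorphism of negative degree.

Let $\preceq$ be the partial order on $W_n$ generated by the relations
$x\preceq y$ whenever $a_{x,y}\ne0$. A subset $Y\subseteq W_n$ is
\emph{convex} if $x\preceq z\preceq y$ and $x,y\in Y$ imply that $z\in Y$.
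For a matrix $m$, write $m_Y$ for its submatrix with rows and columns
in~$Y$. Both $a$ and $a^{-1}$ are supported on the pairs $x\preceq y$.
Therefore,
\begin{equation}\label{E:Convex}
   (a^{-1}\pi a)_Y=(a_Y)^{-1}\pi_Y\,a_Y
   \qquad\text{if $Y$ is convex and $\pi$ is diagonal.}
\end{equation}

\subsection{Cosets and star operations}

We recall two symmetries of the matrix $a$. Both are due to
Jensen~\cite{Je}, and we include the short proofs. Write $\tilde a$ for
the matrix $a$ of $W_{2n}$. For $y,y'\in W_n$ define, in one-line
notation,
\[
  y\diamond y'=\bigl(n+y'(1),\,y(1),\,n+y'(2),\,y(2),\,\dots,\,
       n+y'(n),\,y(n)\bigr)\in W_{2n}.
\]

\begin{Lemma}\label{L:Coset}
The set $Y=\{y\diamond y'\mid y,y'\in W_n\}$ is convex in $W_{2n}$, and
$\tilde a_{x\diamond x',\,y\diamond y'}=a_{x,y}\,a_{x',y'}$. That is,
$\tilde a_Y=a\otimes a$.
\end{Lemma}

\begin{proof}
We have $y\diamond y'=(y,y')d$, where $d=1\diamond1$ is the shortest
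element of the coset $Y=(W_n\times W_n)d$. Passing to shortest coset
representatives preserves the Bruhat order. So $Y$ is a Bruhat interval,
and it is convex by \ref{S1}.

Let $P_0\subseteq P$ be the Borel subgroup and the parabolic subgroup of
$\GL_{2n}$ with Weyl group $W_n\times W_n$. The minimality of $d$ gives an
affine space bundle $X=PdP_0/P_0\to P/P_0$, under which the cell of
$y\diamond y'$ is the preimage of the cell of $(y,y')$. The set $X$ is
open in its closure, which contains the support of
$\mathcal E_{y\diamond y'}$. Hence, the restriction of
$\mathcal E_{y\diamond y'}$ to $X$ is indecomposable
\cite[Proposition~2.11]{JMW}. Pullback along an affine space bundle is
fully faithful, so the pullback of
$\mathcal E_y\boxtimes\mathcal E_{y'}$ is also an indecomposable parity
complex, and it has the same support. The two complexes therefore agree up
to shift \cite[Theorem~2.12]{JMW}. Taking stalks gives
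$\ph_{x\diamond x',y\diamond y'}=\ph_{x,y}\,\ph_{x',y'}$. The same
argument in characteristic zero gives the same formula for $h$. The lemma
follows because $a=h^{-1}\,\ph$ and $Y$ is a Bruhat interval.
\end{proof}

Let $s$ and $t$ be simple transpositions that do not commute, and set
\[
   Z(s,t)=\{z\in W_n\mid s\in\Des(z)\text{ and }t\notin\Des(z)\}.
\]
This set is convex by \ref{S1}. If $z\in Z(s,t)$, then exactly one of $zs$
and $zt$ belongs to $Z(t,s)$. Call this element $z^*$. The bijection
$z\mapsto z^*$ is a \emph{star operation}~\cite[\S4]{KL}.

\begin{Lemma}\label{L:Star}
If $x,y\in Z(s,t)$, then $a_{x^*,y^*}=a_{x,y}$.
\end{Lemma}

\begin{proof}
Let $\HH_s$ be the span of the $b_z$ with $s\in\Des(z)$. By \ref{S1}, this
is also the span of the corresponding $\pb_z$, and similarly for
$\HH_s\cap\HH_t$. So $\HH_s/(\HH_s\cap\HH_t)$ has two bases indexed by
$Z(s,t)$, with transition matrix $a_{Z(s,t)}$. Right multiplication by
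$b_t$ induces a map
\[
   \theta\colon\HH_s/(\HH_s\cap\HH_t)\longrightarrow\HH_t/(\HH_s\cap\HH_t).
\]
For $z\in Z(s,t)$ we have
$b_zb_t=b_{zt}+\sum_{u<z,\,ut<u}\mu(u,z)b_u$. If $u<z$ and
$s\notin\Des(u)$, then $\mu(u,z)=\delta_{u,zs}$ by \cite[\S2.3]{KL}.
Hence, $\theta(b_z)=b_{z^*}$. In particular, $\theta$ is invertible, and
its inverse is induced by $b_s$.

By \ref{S2}, the matrices of $\theta$ and $\theta^{-1}$ in the
$p$-canonical bases have bar-invariant entries in $\N[v^{\pm1}]$. They are
therefore permutation matrices. So there is a bijection $y\mapsto y'$ from
$Z(s,t)$ to $Z(t,s)$ such that $a_{x^*,y'}=a_{x,y}$ for all $x$ and $y$.
Taking $x=y$ shows that $y^*\le y'$. Summing lengths over $Z(s,t)$ now
gives $y'=y^*$.
\end{proof}

\subsection{The doubling theorem}

For a simple transposition $s$, let $\pi_s$ be the diagonal matrix whose
entry at $z$ is $1$ if $s\in\Des(z)$, and $0$ otherwise.

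\begin{Lemma}\label{L:Positive}
Suppose that $B_y$ is perverse for all $y\in W_n$. Then the entries of
$a^{-1}\pi_sa$ are non-negative integers.
\end{Lemma}

\begin{proof}
If $s\in\Des(x)$, then $b_xb_s=(v+v^{-1})b_x$. Otherwise, $b_xb_s$ is a
$\Z$-linear combination of Kazhdan--Lusztig basis elements. Write
$\pb_yb_s=\sum_zm_{z,y}\,\pb_z$, and let $m'_{z,y}\ge0$ be the coefficient
of $v$ in $m_{z,y}$. Expand both sides in the Kazhdan--Lusztig basis. As
$a$ is an integer matrix, comparing coefficients of $v$ gives
$\pi_sa=am'$.
\end{proof}

\begin{Proposition}\label{P:Descents}
Suppose that $B_z$ is perverse for all $z\in W_{2n}$. If $x,y\in W_n$ and
$a_{x,y}\ne0$, then $\Des(x)=\Des(y)$.
\end{Proposition}

\begin{proof}
Fix $1\le i<n$. In $W_{2n}$, set $s=s_{2i-1}$, $t=s_{2i}$ and
$r=s_{2i+1}$. Let $z=y\diamond y'$. Its entries in positions
$2i-1,\dots,2i+2$ are
\[
   (J,j,K,k)=\bigl(n+y'(i),\,y(i),\,n+y'(i+1),\,y(i+1)\bigr).
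\]
Since $j,k\le n<J,K$, we have $z\in Z(s,t)$. If $J<K$, then $z^*=zt$, with
entries $(J,K,j,k)$ in these positions. If $J>K$, then $z^*=zs$, with
entries $(j,J,K,k)$. Therefore,
\begin{equation}\label{E:Or}
   r\in\Des\bigl((y\diamond y')^*\bigr)
   \quad\Longleftrightarrow\quad
   s_i\in\Des(y)\ \text{ or }\ s_i\in\Des(y').
\end{equation}

Let $\tilde\pi$ be the diagonal matrix whose entry at $z\in W_{2n}$ is $1$
if $z\in Z(s,t)$ and $r\in\Des(z^*)$, and $0$ otherwise. By
\eqref{E:Convex} and Lemma~\ref{L:Star}, the star operation identifies
$(\tilde a^{-1}\tilde\pi\tilde a)_{Z(s,t)}$ with
$(\tilde a^{-1}\pi_r\tilde a)_{Z(t,s)}$. This matrix has non-negative
entries by Lemma~\ref{L:Positive}. Hence, so does its submatrix
$(\tilde a^{-1}\tilde\pi\tilde a)_Y$.

Write $\pi=\pi_{s_i}$ and $m=a^{-1}\pi a$, which are matrices for $W_n$.
By Lemma~\ref{L:Coset}, $a$ is an integer matrix, and hence so is $m$. By
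\eqref{E:Or}, $\tilde\pi_Y=\pi\otimes1+1\otimes\pi-\pi\otimes\pi$. So
\eqref{E:Convex} and Lemma~\ref{L:Coset} give
\[
   (\tilde a^{-1}\tilde\pi\tilde a)_Y=m\otimes1+1\otimes m-m\otimes m .
\]
If $x\ne y$, then the entry of this matrix in row $x\diamond x$ and column
$y\diamond y$ is $-(m_{x,y})^2$. This entry is non-negative, so $m$ is
diagonal. As $a$ is unitriangular, $m$ and $\pi$ have the same diagonal.
Hence, $m=\pi$, which says that $a$ commutes with $\pi_{s_i}$. This holds
for every $i$, proving the proposition.
\end{proof}

We finish using the generalised $\tau$-invariant. Suppose that every
sequence of star operations that can be applied to $x\in W_n$ can also be
applied to $y\in W_n$, and that the two results always have the same right
descent set. The empty sequence is allowed here. Then $x$ and $y$ have the
same Robinson--Schensted recording tableau; see \cite[\S6]{Vo} and
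\cite[\S5]{KL}.

\begin{Theorem}\label{T:Doubling}
If $p$ is a torsion prime for $W_n$, then $B_z$ is not perverse for some
$z\in W_{2n}$.
\end{Theorem}

\begin{proof}
Suppose that $B_z$ is perverse for all $z\in W_{2n}$. Let $x,y\in W_n$
with $a_{x,y}\ne0$. By Proposition~\ref{P:Descents}, $\Des(x)=\Des(y)$, so
the same star operations apply to $x$ and to $y$. For each of these,
$a_{x^*,y^*}\ne0$ by Lemma~\ref{L:Star}, so the argument can be repeated.
Hence, $x$ and $y$ have the same recording tableau. By \ref{S1}, the same
is true of $x^{-1}$ and $y^{-1}$, so $x$ and $y$ also have the same
insertion tableau. Therefore, $x=y$. Thus, $a$ is the identity matrix and
$p$ is not a torsion prime for $W_n$.
\end{proof}

\subsection{Torsion in small rank}

Williamson \cite[\S6]{Wi:Torsion} proved that $p$ is a torsion prime for
$W_{3\ell+5}$ whenever $p$ divides a non-zero entry of a word of length
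$\ell$ in the matrices
$\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$ and
$\bigl(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\bigr)$. To apply this
to every prime we use a weak form of an estimate of Yao and
Knuth~\cite{YK}.

\begin{Lemma}\label{L:Euclid}
The prime $p$ is an entry of such a word of length
$\ell\le\frac{2p}{p-1}(1+\log p)^2$.
\end{Lemma}

\begin{proof}
For $1\le u<p$, run Euclid's algorithm. That is, set $r_{-1}=p$, $r_0=u$
and $r_{j-1}=c_jr_j+r_{j+1}$, ending with $r_k=1$ and $r_{k+1}=0$. Read
backwards, this exhibits $(p,u)$ as a column of a word of length
$c_0+\dots+c_k$. Set $q_{-1}=0$, $q_0=1$ and $q_{j+1}=c_jq_j+q_{j-1}$. By
induction,
\[
   q_jr_{j-1}+q_{j-1}r_j=p\qquad\text{and}\qquad
   r_j\equiv(-1)^jq_ju\pmod p .
\]
For $0\le j\le k$, it follows that $1\le q_j,r_j<p$ and
$c_j\le p/(q_jr_j)$. For fixed $u$ the pairs $(q_j,r_j)$ are distinct. By
the congruence, a given pair $(q,r)$ occurs for at most two values of $u$.
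So the lengths of these $p-1$ words add up to at most
$2p\bigl(\sum_{q<p}1/q\bigr)^2\le2p(1+\log p)^2$.
\end{proof}

\begin{Corollary}\label{C:SmallRank}
If $p>10^8$, then there exist $n\le14(\log p)^2$ and $y\in W_n$ such that
$B_y$ is not perverse.
\end{Corollary}

\begin{proof}
Since $\log p>18$, Lemma~\ref{L:Euclid} gives $\ell\le2.25(\log p)^2$, so
that $3\ell+5\le7(\log p)^2$. Now apply Theorem~\ref{T:Doubling}.
\end{proof}

\section{Frobenius towers and KLR algebras}\label{S:Towers}

This section proves Theorem~\ref{M:Transfer}. We use one cyclotomic KLR
algebra $A_n$ that maps both onto an endomorphism algebra of Soergel
modules and into a block. A comparison of traces shows that the second map
is injective on a well-chosen corner of $A_n$.

\subsection{Top functionals and towers}

\begin{Definition}\label{D:Frobenius}
A \emph{Frobenius algebra of degree $2d$} is a finite dimensional
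commutative graded algebra $T=\bigoplus_{j=0}^{2d}T_j$, with $T_0=\kk$,
together with a linear form $\operatorname{tr}$ that vanishes below degree
$2d$ and for which the pairing $(z,z')\mapsto\operatorname{tr}(zz')$ is
non-degenerate.
\end{Definition}

In the language of~\cite{MS}, $\operatorname{tr}$ is a top functional. The
space $T_{2d}$ is one dimensional, and it is contained in every non-zero
graded ideal of $T$.

The next lemma is the rank one step of the RaFH-CRaFH trick
\cite[\S\S6.6--6.7]{MS}. As in~\cite{Sa}, we allow the cyclotomic
polynomial to have coefficients in the Frobenius algebra. In topology, the
lemma is familiar from the cohomology of projective bundles.

\begin{Lemma}\label{L:Floor}
Let $T$ be a Frobenius algebra of degree $2d$. Let $g\in T[X]$ be
homogeneous, where $\deg X=2$, and monic of degree $l\ge1$ in $X$. Then
$T[X]/(g)$ is a Frobenius algebra of degree $2(d+l-1)$.
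\end{Lemma}

\begin{proof}
The algebra $T[X]/(g)$ is free over $T$ with basis $1,X,\dots,X^{l-1}$.
Set $\operatorname{Tr}(zX^j)=\delta_{j,l-1}\operatorname{tr}(z)$, for
$z\in T$ and $0\le j<l$. This form vanishes below degree $2(d+l-1)$. If
$u=z_0+\dots+z_jX^j$ with $z_j\ne0$, then
$\operatorname{Tr}(uz'X^{l-1-j})=\operatorname{tr}(z_jz')$, which is
non-zero for some $z'\in T$.
\end{proof}

\begin{Example}\label{Ex:Tower}
Start with $\kk$ and adjoin a root $x_1$ of $X^n$, then a root $x_2$ of
$X^n/(X-x_1)$, and so on. After $n$ steps we obtain the universal
commutative algebra in which $X^n=(X-x_1)\cdots(X-x_n)$, which is $C$.
Repeat these $n$ steps, and then adjoin a root of $X^N$. By
Lemma~\ref{L:Floor}, $C$ is a Frobenius algebra of degree $n(n-1)$, and
\[
    T_{n,N}=C\otimes C\otimes\kk[X]/(X^N)
\]
is a Frobenius algebra of degree $2\bigl(n(n-1)+N-1\bigr)$.
\end{Example}

\begin{Lemma}\label{L:Compare}
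Let $\BB$ be a finite dimensional graded algebra with a symmetrising form
that vanishes outside degree $2w$. Let $f\ne0$ be a homogeneous idempotent
of $\BB$.
\begin{enumerate}[label=\upshape\alph*)]
\item If $T$ is a Frobenius algebra of degree $2w$, then every surjective
  graded homomorphism $T\to f\BB f$ is an isomorphism.
\item If $f\BB f$ is generated by an element $y$ of degree $2$, then
  $y^{w+1}=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The form is non-degenerate on $f\BB f$, so $(f\BB f)_{2w}\ne0$. In~a), the
kernel is therefore a graded ideal that does not contain $T_{2w}$, and so
it is zero. In~b), the form vanishes on the ideal generated by $y^{w+1}$.
\end{proof}

\subsection{The algebra $A_n$}

We use KLR algebras~\cite{KhL,Ro:2KM} only for the line and for the cycle
with $p$ vertices. Let $I$ be the vertex set. For $\gamma\in\N I$, let
$I^\gamma$ be the set of words of content $\gamma$. The KLR algebra
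$\RR_\gamma$ is generated by idempotents $e(\bi)$, for $\bi\in I^\gamma$,
together with dots $y_k$ of degree $2$ and crossings $\psi_k$. Dots slide
through crossings of strands of different colours. If $i_k\ne i_{k+1}$,
then
\begin{equation}\label{E:Quadratic}
   \psi_k^2e(\bi)=\begin{cases}
      \pm(y_k-y_{k+1})e(\bi)&\text{if $i_k$ and $i_{k+1}$ are adjacent,}\\
      e(\bi)&\text{otherwise.}
   \end{cases}
\end{equation}
The signs depend on an orientation, and they can be changed by rescaling
the crossings. For any choice of reduced expressions, the elements
$\psi_\sigma y_1^{c_1}y_2^{c_2}\cdots e(\bi)$ form a basis of $\RR_\gamma$
\cite[Theorem~2.5]{KhL}.

Now take the line with vertices $1-n,\dots,n-1$. Let $\beta$ be the
content in which $j$ has multiplicity $n-|j|$.

\begin{Definition}
Let $A_n$ be the quotient of $\RR_\beta$ by the ideal generated by $y_1^n$
and by the idempotents $e(\bi)$ with $i_1\ne0$.
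\end{Definition}

This is a cyclotomic KLR algebra of level $n$, so it is finite
dimensional. Consider the word
\[
   \bi_0=0^n\,1^{n-1}\,2^{n-2}\cdots(n-1)^1\,
        (-1)^{n-1}\,(-2)^{n-2}\cdots(1-n)^1 ,
\]
where exponents denote repetitions. Let $f_j(X)=\prod_k(X-y_k)$, where $k$
runs over the positions of colour $j$ in $\bi_0$. Let $\mathrm{Pol}$ be
the polynomial ring in the dots, and let $S$ be its subalgebra generated
by the coefficients of all of the $f_j$. By the basis theorem,
$e(\bi_0)\RR_\beta e(\bi_0)$ is a tensor product of nilHecke algebras. It
is therefore equal to $\End_S(\mathrm{Pol})$, which is a matrix algebra
over $S$ \cite[\S2.2]{KhL}. Fix a homogeneous diagonal matrix unit
$\varepsilon$ in this algebra, so that
$\varepsilon\RR_\beta\varepsilon\cong S$.

\begin{Proposition}\label{P:Corner}
There is a surjective graded homomorphism
$C\otimes C\to\varepsilon A_n\varepsilon$.
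\end{Proposition}

\begin{proof}
We have $\varepsilon A_n\varepsilon=S/K$, where $K$ is the ideal of matrix
entries of the elements of $\End_S(\mathrm{Pol})$ that vanish in $A_n$.

Let $k$ be the first position of colour $j$ in $\bi_0$. Suppose that
$g\in S[X]$ and that $g(y_k)e(\bi_0)=0$ in $A_n$. We claim that $f_j$
divides $g$ modulo $K$. Let $\sum_cg_cX^c$ be the remainder of $g$ modulo
$f_j$. The operator $g(y_k)$ sends $1\in\mathrm{Pol}$ to
$\sum_cg_cy_k^c$. The powers $y_k^c$, for $0\le c<n-|j|$, are part of an
$S$-basis of $\mathrm{Pol}$. So every $g_c$ is a matrix entry of $g(y_k)$,
and the claim follows.

For $j=0$ we can take $g=X^n$, so $f_0=X^n$ modulo $K$. For $j\ne0$, let
$j'$ be the neighbour of $j$ that is closer to $0$. Pull the $k$th strand
of $e(\bi_0)$ to the far left and back again. The resulting element is
zero in $A_n$, because it passes through a word that starts with $j$. The
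strand crosses every strand of colour $j'$, and no other strand whose
colour is equal or adjacent to $j$. By \eqref{E:Quadratic}, this element
is $\pm f_{j'}(y_k)e(\bi_0)$. Hence, $f_j$ divides $f_{j'}$ modulo $K$.

Set $f_{\pm n}=1$. For $1\le j\le n$, there are now elements
$x_j,x_j'\in S/K$ of degree $2$ with $f_{j-1}=(X-x_j)f_j$ and
$f_{1-j}=(X-x'_j)f_{-j}$. These elements generate $S/K$, and
$\prod_j(X-x_j)=X^n=\prod_j(X-x'_j)$. The result follows from the
universal property of $C$.
\end{proof}

\subsection{From $A_n$ to Soergel modules}

The geometry in the next proof is taken from \cite[\S8.1]{KS} and
\cite[\S4.1]{Wi:James}.

\begin{Proposition}\label{P:Soergel}
Suppose that $p>n$. There is a Soergel bimodule $M$ for $W_n$, containing
a shift of every $B_y$ as a summand, and a surjective graded homomorphism
$\Psi\colon A_n\to\End^\bullet_C(\overline M)$ such that
$\Psi(\varepsilon)\overline M$ is a shift of $C$.
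\end{Proposition}

\begin{proof}
Orient the line towards $0$, and let $V_j=\mathbb C^{n-|j|}$. The group
$G=\prod_j\GL(V_j)$ acts on the space $\mathcal X$ of representations of
this quiver on $\bigoplus_jV_j$. For $\bi\in I^\beta$, consider the
variety of representations in $\mathcal X$ equipped with a complete flag
of subrepresentations whose $k$th subquotient sits at the vertex $i_k$.
Let $\mathcal L_\bi$ be the direct image on $\mathcal X$ of its constant
sheaf, shifted by its dimension, and set
$\mathcal L=\bigoplus_\bi\mathcal L_\bi$.

Extending~\cite{VV}, Maksimau~\cite{Mak} proved the following; see also
\cite[\S3]{Wi:James}. There is a graded isomorphism
$\RR_\beta\cong\Ext^\bullet_G(\mathcal L,\mathcal L)$. It sends $e(\bi)$
to the projection onto $\mathcal L_\bi$, and it sends $y_k$ to the first
Chern class of the $k$th subquotient of the flag. Moreover, $\mathcal L$
is a parity complex that contains a shift of the indecomposable parity
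sheaf of every $G$-orbit as a summand.

Let $U\subseteq\mathcal X$ be the open set on which all arrows are
injective. Restriction to $U$ is surjective on extensions between parity
complexes \cite[Corollary~2.9]{JMW}. The group $\prod_{j\ne0}\GL(V_j)$
acts freely on $U$, and the quotient is the variety of pairs of complete
flags in $V_0$. So $G$-equivariant parity complexes on $U$ are the same as
Borel-equivariant parity complexes on the flag variety. Let $M$ correspond
to $\mathcal L|_U$ under \ref{S4}. It contains a shift of every $B_y$, and
by \ref{S5} we obtain a surjection
$\Psi\colon\RR_\beta\to\End^\bullet_C(\overline M)$.

If $i_1\ne0$, then the first step of a flag of type $\bi$ lies in the
kernel of an arrow. So $\mathcal L_\bi|_U=0$ and $\Psi(e(\bi))=0$. If
$i_1=0$, then $y_1e(\bi)$ is a root of $\prod_{k:\,i_k=0}(X-y_k)e(\bi)$.
Up to sign, the lower coefficients of this monic polynomial are the
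equivariant Chern classes of $V_0$. These act on $M$ as elements of $R$ of
positive degree, so they act as zero on $\overline M$. Hence,
$\Psi(y_1^n)=0$ and $\Psi$ factors through $A_n$.

Finally, every graded flag of type $\bi_0$ is a flag of subrepresentations
at every point of $\mathcal X$. So $\mathcal L_{\bi_0}$ is a non-zero sum
of shifts of the constant sheaf, and $\Psi(e(\bi_0))\overline M$ is a
non-zero sum of shifts of $C$. The ideal generated by $\varepsilon$
contains $e(\bi_0)$, so $\Psi(\varepsilon)\ne0$. By
Proposition~\ref{P:Corner}, the summand $\Psi(\varepsilon)\overline M$ has
a local endomorphism algebra. It is therefore a shift of~$C$.
\end{proof}

\begin{Corollary}\label{C:Negative}
Suppose that $p>n$ and that $B_y$ is not perverse, for some $y\in W_n$.
Then there exist a homogeneous primitive idempotent $f\in A_n$ and a
homogeneous element $g\in fA_nf$ of negative degree such that
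$\varepsilon A_n\,g\,A_n\varepsilon\ne0$.
\end{Corollary}

\begin{proof}
Decompose $1\in A_n$ into homogeneous primitive idempotents. Their images
under $\Psi$ are zero or primitive. By \ref{S5} and the Krull--Schmidt
theorem, one of them, say $f$, cuts out a shift of $\overline{B_y}$.

A non-zero endomorphism of $B_y$ of lowest degree has negative degree, and
it is non-zero in $\kk\otimes_R\End^\bullet(B_y)$. By \ref{S5}, it induces
a non-zero endomorphism $\bar g$ of $\overline{B_y}$. As $C$ is a
Frobenius algebra, $\overline{B_y}$ is both a quotient and a submodule of
a free $C$-module. So there are maps $\phi\colon C\to\overline{B_y}$ and
$\phi'\colon\overline{B_y}\to C$ with $\phi'\bar g\phi\ne0$. Since $\Psi$
is surjective, $\bar g$ lifts to a homogeneous element $g\in fA_nf$, and
$\phi$ and $\phi'$ lift to $fA_n\varepsilon$ and $\varepsilon A_nf$.
\end{proof}

\subsection{From $A_n$ to blocks of symmetric groups}

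Now let $I=\Z/p\Z$ be the cycle. For $\gamma\in\N I$, let $\BB_\gamma$ be
the quotient of $\RR_\gamma$ by the ideal generated by $y_1$ and by the
$e(\bi)$ with $i_1\ne0$. By~\cite{BK:Iso}, the non-zero algebras
$\BB_\gamma$ are the blocks of the symmetric groups over $\kk$. The
partitions in $\BB_\gamma$ are those with residue content $\gamma$, and
$e(\bi)\ne0$ in $\BB_\gamma$ if and only if $\bi$ is the residue sequence
of a standard tableau. By \cite[\S6]{HM}, a block of weight $w$ has a
symmetrising form that vanishes outside degree $2w$.

Let $\rho$ be a non-empty $p$-core, with content $\alpha$. Then $\rho$ is
the only partition of content $\alpha$, and $\BB_\alpha$ is a matrix
algebra. Fix a homogeneous primitive idempotent $e_\rho\in\BB_\alpha$.
Placing diagrams side by side gives a non-unital graded homomorphism
$\BB_\alpha\otimes\RR_\gamma\to\BB_{\alpha+\gamma}$. The next lemma is an
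elementary case of the theory of minimal
categorifications~\cite{CR,Ro:2KM}.

\begin{Lemma}\label{L:Onto}
Suppose that no removable node of $\rho$ has its residue in the support of
$\gamma$. Let $e$ be the image of $e_\rho\otimes1$ in
$\BB_{\alpha+\gamma}$. Then $x\mapsto e_\rho\otimes x$ defines a
surjection $\RR_\gamma\to e\BB_{\alpha+\gamma}e$.
\end{Lemma}

\begin{proof}
Let $m=|\rho|$, and let $e'$ be the sum of the $e(\bi)$ with
$\bi\in I^\alpha\times I^\gamma$. By the basis theorem,
$e'\RR_{\alpha+\gamma}e'$ is generated as an
$\RR_\alpha\otimes\RR_\gamma$-bimodule by elements $\psi_\sigma e(\bi)$.
Here $\sigma$ is a shortest double coset representative for the
corresponding Young subgroup, and both $\bi$ and $\sigma\bi$ belong to
$I^\alpha\times I^\gamma$.

If $\sigma\ne1$, then $\sigma(m)>m$, so $i_m$ is in the support of
$\gamma$. On the other hand, in a standard tableau with residue sequence
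$\bi$, the entry $m$ would occupy a removable node of $\rho$. So there is
no such tableau, and $e(\bi)=0$ in $\BB_{\alpha+\gamma}$. Hence,
$\BB_\alpha\otimes\RR_\gamma$ maps onto $e'\BB_{\alpha+\gamma}e'$. The
lemma follows since $e_\rho\BB_\alpha e_\rho=\kk e_\rho$.
\end{proof}

\begin{Proposition}\label{P:Block}
Suppose that $p\ge2n+2$ and $N\ge1$. Set $w=n(n-1)+N-1$. There is a block
$\BB$ of weight $w$, a homogeneous idempotent $e\in\BB$, and a surjective
graded homomorphism
\[
   \Phi\colon A_n\otimes\kk[X]/(X^N)\longrightarrow e\BB e
\]
that is injective on $\varepsilon A_n\varepsilon\otimes\kk[X]/(X^N)$.
\end{Proposition}

\begin{proof}
\emph{The block.} Take an abacus with runners $1,\dots,p$. Put $n$ beads
on each of the runners $1,\dots,n$, and put $N$ beads on runner $2n+1$,
all as high as possible. Let $\rho$ be the resulting $p$-core and let
$\alpha$ be its content. Moving a bead from runner $r$ to runner $r+1$
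adds a node whose residue is $r$ plus a constant.

For $|j|<n$, identify the vertex $j$ of the line with the residue of the
moves from runner $n+j$ to runner $n+j+1$. We call this residue
\emph{colour} $j$. Let $\star$ be the residue of the moves from runner
$2n+1$ to runner $2n+2$. Since $p\ge2n+2$, the colours form a line in the
cycle, and $\star$ is neither equal nor adjacent to any of them. The core
$\rho$ has no removable node of any of these residues, and it has no
addable node of colour $j\ne0$.

Set $\BB=\BB_{\alpha+\beta+\star}$. In the top row of the abacus, move the
first $n$ beads $n$ places to the right, and move the remaining bead one
place to the right. This gives a partition of content
$\alpha+\beta+\star$. Each bead outside the top row now has exactly one
gap above it. So $\BB$ has weight $n(n-1)+N-1=w$.

\emph{The homomorphism.} We have $\RR_\star=\kk[X]$. As $\star$ is not in
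the support of $\beta$, the basis theorem shows that
$\RR_\beta\otimes\RR_\star$ is the corner of $\RR_{\beta+\star}$ given by
the words that end in $\star$. So Lemma~\ref{L:Onto} gives a surjection
$\Phi\colon\RR_\beta\otimes\kk[X]\to e\BB e$, where $e=\Phi(1)$. If $\bi$
does not start with colour $0$, then $\Phi(e(\bi)\otimes1)=0$, because
$\rho$ has no suitable addable node.

Adding a single node of colour $0$ to $\rho$ gives a block of weight
$n-1$. By Lemma~\ref{L:Onto} and Lemma~\ref{L:Compare}b), the $n$th power
of the new dot, multiplied by $e_\rho$, vanishes in this block. Adding the
remaining strands shows that $\Phi(y_1^n\otimes1)=0$.

In the same way, adding a node of residue $\star$ to $\rho$ gives a block
of weight $N-1$. So the $N$th power of the dot, multiplied by $e_\rho$,
vanishes on a strand of residue $\star$ in position $|\rho|+1$. By
\eqref{E:Quadratic}, the last strand can be conjugated into this position.
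Hence, $\Phi(1\otimes X^N)=0$, and $\Phi$ factors through
$A_n\otimes\kk[X]/(X^N)$.

\emph{Injectivity.} Starting from $\rho$, make the moves of colour $j$ in
the top $n-|j|$ rows of the abacus, in the order prescribed by $\bi_0$.
Then make one move of residue $\star$. All of these moves are possible, so
the image of $1\otimes e(\bi_0)\otimes1\in
\BB_\alpha\otimes\RR_\beta\otimes\RR_\star$ in $\BB$ is non-zero. This
element lies in the ideal generated by
$e_\rho\otimes\varepsilon\otimes1$. Hence,
$e_0=\Phi(\varepsilon\otimes1)\ne0$. By Proposition~\ref{P:Corner}, we
have graded surjections
\[
   T_{n,N}\longrightarrow\varepsilon A_n\varepsilon\otimes\kk[X]/(X^N)
     \overset{\Phi}\longrightarrow e_0\BB e_0 .
\]
By Example~\ref{Ex:Tower}, $T_{n,N}$ is a Frobenius algebra of degree
$2w$. So the composite is an isomorphism by Lemma~\ref{L:Compare}a).
Therefore, both maps are isomorphisms.
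\end{proof}

\begin{Theorem}\label{T:Transfer}
Suppose that $p\ge2n+2$ and that $B_y$ is not perverse, for some
$y\in W_n$. Let $w\ge n(n-1)$. Then there is a block $\BB$ of weight $w$
and a homogeneous primitive idempotent $f'\in\BB$ such that $f'\BB f'$ is
non-zero in some negative degree.
\end{Theorem}

\begin{proof}
Apply Proposition~\ref{P:Block} with $N=w-n(n-1)+1$, and take $f$ and $g$
from Corollary~\ref{C:Negative}. The map $\Phi$ is injective on the
non-zero space $\varepsilon A_ngA_n\varepsilon\otimes1$, so
$\Phi(g\otimes1)\ne0$. This element has negative degree and lies in
$f'\BB f'$, where $f'=\Phi(f\otimes1)$. Finally, $f'\BB f'$ is a non-zero
quotient of the local algebra $fA_nf\otimes\kk[X]/(X^N)$, so $f'$ is
primitive.
\end{proof}

\section{Gradings on blocks with abelian defect groups}\label{S:Gradings}

In this section we compare an arbitrary grading with the KLR grading, and
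then deduce Theorem~\ref{M:Main}. Following Rouquier~\cite{Ro:Aut}, we
view a grading on a finite dimensional algebra $A$ as a cocharacter of the
algebraic group $\Aut(A)$. Throughout, $1\le w<p$.

\subsection{The local block}

Let $D=(\Z/p\Z)^w$ and $E=(\Z/p\Z)^\times\wr W_w$, and set
$\Gamma=\kk[D\rtimes E]$. Every block of weight $w$ is derived equivalent
to $\Gamma$ \cite{CK}, \cite[Theorem~7.6]{CR}. The identity component
$\Out^0(A)$ of the outer automorphism group is a derived invariant, as an
algebraic group~\cite{HS,Ro:Aut}.

The order of $E$ is prime to $p$. So the square of the radical of $\kk D$
has an $E$-stable complement $V$ in the radical, and
\[
   \Gamma\cong\bigl(\Sym(V)/(u^p\mid u\in V)\bigr)\rtimes E .
\]
Here $V$ is the monomial representation of $E$, which is faithful and
irreducible. The \emph{radical grading} on $\Gamma$ puts $\kk E$ in degree
$0$ and $V$ in degree $1$.

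\begin{Lemma}\label{L:Derivations}
Every derivation of $\Gamma$ of degree zero is the sum of an inner
derivation $[z,-]$, with $z\in\kk E$, and a multiple of the Euler
derivation.
\end{Lemma}

\begin{proof}
Let $\delta$ be a derivation of degree zero. As $\kk E$ is separable, we
can subtract an inner derivation and assume that $\delta(\kk E)=0$. For
$u\in V$, write $\delta(u)=\sum_{g\in E}\delta_g(u)g$, where
$\delta_g\in\End(V)$.

Let $g\ne1$, and choose $0\ne x\in V$ such that $g(x)=\zeta x$ with
$\zeta\ne1$. The coefficient of $g$ in $\delta(x^p)=0$ is
\[
   (1+\zeta+\dots+\zeta^{p-1})\,x^{p-1}\delta_g(x)
      =(\zeta-1)^{p-1}x^{p-1}\delta_g(x).
\]
Hence, $\delta_g(x)$ is a multiple of $x$, say
$\delta_g(x)=c_g(\zeta-1)x$. For $u\in V$, applying $\delta$ to $ux=xu$
gives
\[
   \delta_g(u)\bigl(g(x)-x\bigr)=\delta_g(x)\bigl(g(u)-u\bigr).
\]
Since $p>2$, this is an identity in $\Sym^2(V)$, so we can cancel $x$.
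Therefore, $\delta_g=c_g(g-1)$.

Since $\delta(\kk E)=0$, we have $\delta_{hgh^{-1}}=h\delta_gh^{-1}$ for
all $g,h\in E$. So $z=\sum_{g\ne1}c_gg$ is central in $\kk E$, and
$\delta_1$ is a scalar by Schur's lemma. The derivation $\delta-[z,-]$
vanishes on $\kk E$ and acts on $V$ by this scalar, as required.
\end{proof}

\begin{Proposition}\label{P:Rank}
Let $A$ be Morita equivalent to a block of weight $w$. Then every torus in
$\Out^0(A)$ has dimension at most one.
\end{Proposition}

\begin{proof}
By derived invariance, we can replace $A$ with $\Gamma$. Let $G_0$ be the
group of graded automorphisms of $\Gamma$, and let $G_1$ be its normal
subgroup of conjugations by units of $\kk E$. The Lie algebra of $G_0$
embeds in the space of derivations of degree zero. The dimension of $G_1$
is $\dim\kk E-\dim(\kk E\cap Z(\Gamma))$, which is also the dimension of
the space of derivations $[z,-]$ with $z\in\kk E$. By
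Lemma~\ref{L:Derivations}, $\dim G_0/G_1\le1$.

Choose a maximal torus of $\Aut(\Gamma)$ that contains the image of the
radical grading. This torus is contained in $G_0$, so its image in
$\Out^0(\Gamma)$ has dimension at most one. That image is a maximal torus
of $\Out^0(\Gamma)$.
\end{proof}

\subsection{Proportionality of gradings}

If $A$ is Morita equivalent to a block, then we give $A$ a KLR grading as
in Section~\ref{S:Notation}, and we denote it by $\deg$.

\begin{Theorem}\label{T:Proportional}
Let $A$ be Morita equivalent to a block of weight $w$, and let $\deg'$ be
any grading on $A$. After transporting $\deg'$ by an automorphism of $A$,
the following holds. There is a rational number $c$, and a decomposition
$1=f_1+\dots+f_l$ into orthogonal primitive idempotents that are
homogeneous for both gradings, such that $\deg'=c\cdot\deg$ on $f_iAf_i$
for all $i$.
\end{Theorem}

\begin{proof}
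Let $\chi$ and $\chi'$ be the cocharacters of $\Aut(A)$ given by $\deg$
and $\deg'$. Maximal tori are conjugate, so we can assume that $\chi$ and
$\chi'$ take values in the same torus. They then define a $\Z^2$-grading,
and we choose the $f_i$ to be homogeneous for it. By
Proposition~\ref{P:Rank}, there are integers $(m,m')\ne(0,0)$ such that
$\eta=m'\chi'-m\chi$ takes values in the inner automorphisms.

Let $t\in\kk^\times$, and suppose that $\eta(t)$ is conjugation by $u$.
Since $\eta(t)$ fixes $f_i$, the unit $u$ commutes with $f_i$. So
$\eta(t)$ restricts to an inner automorphism of the local algebra
$f_iAf_i$, and such an automorphism is unipotent. It is also
diagonalisable, so it is the identity. That is, $m'\deg'=m\deg$ on
$f_iAf_i$. Because of the symmetrising form, $f_iAf_i$ is non-zero in KLR
degree $2w>0$. Hence, $m'\ne0$, and we can take $c=m/m'$.
\end{proof}

\subsection{Blocks with no non-negative grading}

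We can now prove our main result.

\begin{Theorem}\label{T:Main}
Suppose that $p\ge2n+2$, that $B_y$ is not perverse for some $y\in W_n$,
and that $n(n-1)\le w<p$. Then there is a block $\BB$ of weight $w$ of a
symmetric group such that every non-negative grading on an algebra Morita
equivalent to $\BB$ is trivial. In particular, such a block exists
whenever $p>10^8$ and $200(\log p)^4\le w<p$.
\end{Theorem}

\begin{proof}
Let $\BB$ be the block given by Theorem~\ref{T:Transfer}. Let $A$ be
Morita equivalent to $\BB$, and let $\deg'$ be a non-negative grading on
$A$. Take $c$ and $f_1,\dots,f_l$ as in Theorem~\ref{T:Proportional}. For
some $i$, the algebra $f_iAf_i$ is non-zero in a negative KLR degree, as
well as in KLR degree $2w$. Since $\deg'$ is non-negative, this forces
$c=0$. So every algebra $f_jAf_j$ is concentrated in degree zero for
$\deg'$.

Now let $0\ne x\in f_jAf_k$ be homogeneous for $\deg'$. As $A$ is a
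symmetric algebra, there is a homogeneous element $x'\in f_kAf_j$ with
$xx'\ne0$. Then $\deg'x+\deg'x'=0$, and both terms are non-negative.
Hence, $\deg'x=0$, and the grading is trivial.

For the last statement, take $n\le14(\log p)^2$ as in
Corollary~\ref{C:SmallRank}. Then $n(n-1)\le196(\log p)^4\le w$ and
$2n+2\le p$.
\end{proof}

\begin{Corollary}
Let $\BB$ be as in Theorem~\ref{T:Main}. No grading on $\BB$ that is
obtained from the radical grading on $\Gamma$ by transfer along a derived
equivalence, or along a stable equivalence of Morita type, is
non-negative. Hence, Rouquier's question has a negative answer.
\end{Corollary}

\begin{proof}
By construction~\cite{Ro:Aut}, a transferred grading lifts the cocharacter
of $\Out^0(\BB)\cong\Out^0(\Gamma)$ that is defined by the radical
grading. This cocharacter is non-trivial, because the radical grading acts
non-trivially on the centre of $\Gamma$. For example, the central element
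$\sum_{x\in D}x$ has positive degree. So a transferred grading is
non-trivial, and Theorem~\ref{T:Main} applies.
\end{proof}

\begin{Example}
The Fibonacci number $p=28657$ is prime. It is an entry of
$\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)^{11}$, which is
a word of length $22$ in the two elementary matrices. So $p$ is a torsion
prime for $W_{71}$, and by Theorem~\ref{T:Doubling} there is a
non-perverse indecomposable parity sheaf on the flag variety of
$\GL_{142}$. Theorem~\ref{T:Main} applies to every weight $w$ with
$142\cdot141=20022\le w<28657$.
\end{Example}

\begin{Remark}
We have not tried to optimise the constants. We do not know the smallest
prime, or the smallest weight, for which the conclusion of
Theorem~\ref{T:Main} holds.
\end{Remark}

\section*{Index of notation}

\noindent
\begin{tabular}{@{}lll@{}}\toprule
\emph{Symbol}&\emph{Meaning}&\emph{Section}\\\midrule
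$W_n$, $\Des(y)$ & symmetric group and right descent set & 1\\
$B_y$, $C$ & indecomposable Soergel bimodule and coinvariant algebra & 2.1\\
$b_y$, $\pb_y$, $a$ & the two canonical bases and their transition matrix & 2.1\\
$y\diamond y'$, $z^*$ & interleaving and star operation & 2.2\\
$\pi_s$ & projection onto the elements with descent $s$ & 2.3\\
$T_{n,N}$ & the Frobenius tower & 3.1\\
$\RR_\gamma$, $A_n$, $\varepsilon$ & KLR algebra, level $n$ quotient, corner idempotent & 3.2\\
$\BB_\gamma$ & block of a symmetric group & 3.4\\
$\Gamma$ & the local block $\kk[D\rtimes E]$ & 4.1\\\bottomrule
\end{tabular}

\end{document}
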